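\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\disagree}{disagree}
\DeclareMathOperator{\ch}{ch}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Subpolynomial Approximations for Correlation Clustering\\ with Local Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Correlation Clustering, the edges of a weighted graph are labeled positive or negative, and we look for a partition of the vertices that respects the labels as far as possible. Each vertex is charged the weight of the violated edges incident to it, and the $\ell_q$ objective is the $\ell_q$ norm of these charges. On arbitrary graphs, the best known approximation ratios were $\tilde O(n^{\frac12-\frac1{2q}})$, due to Kalhan, Makarychev and Zhou (NeurIPS '19), and $O(\sqrt n)$ for $q=\infty$, due to Charikar, Gupta and Schwartz (IPCO '17). We give a randomized polynomial-time algorithm whose ratio is $n^{o(1)}$ for every $q$ and polylogarithmic for $q=\infty$. We also show that for $q=\infty$ some positive power of $\log n$ is necessary, unless NP has randomized quasi-polynomial time algorithms.
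\end{abstract}

\section{Introduction}

Correlation Clustering, introduced by Bansal, Blum and Chawla~\cite{BBC}, models the task of grouping items from noisy pairwise judgments. The items are the $n$ vertices of a weighted graph. A positive edge asks for its endpoints to share a cluster, and a negative edge asks for them to be separated. An edge whose request is not met is in \emph{disagreement}.

A clustering with few disagreements in total may still place most of them on a few vertices. Puleo and Milenkovic~\cite{PM} therefore proposed to record the disagreements at each vertex and to minimize the $\ell_q$ norm of the resulting vector. The case $q=1$ is the classical problem, and the case $q=\infty$ is called Min Max Correlation Clustering.

These objectives have constant factor approximations on complete unweighted graphs. On arbitrary graphs, only polynomial ratios were known for any fixed $q>1$. The main theorem of Kalhan, Makarychev and Zhou~\cite{KMZ} gives the ratio $O(n^{\frac12-\frac1{2q}}\log^{\frac12+\frac1{2q}}n)$. They also show that their relaxation has integrality gap $\Omega(n^{\frac12-\frac1{2q}})$, even for $s$--$t$ cuts.

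\medskip
\textbf{Our contributions.} We remove the polynomial factor for every $q$.

\begin{theorem}\label{thm:main}
For every $q\in[1,\infty]$, there is a randomized polynomial-time algorithm for minimum $\ell_q$ disagreements on arbitrary weighted graphs that, with high probability, has approximation ratio
$$O(\log^{20}n)\cdot\exp\Big(O\Big(\sqrt{\tfrac{\log n\,\log\log n}{q}}\Big)\Big).$$
For $q\ge\log_2 n$, and in particular for Min Max Correlation Clustering, the ratio is $O(\log^{20}n)$. The hidden constants and the degree of the running time do not depend on $q$.
\end{theorem}

For $\ell_2$ the ratio drops from $\tilde O(n^{1/4})$ to $n^{o(1)}$, and for $\ell_\infty$ it drops from $O(\sqrt n)$ to a power of $\log n$. The theorem also covers $s$--$t$ Cut, Multiway Cut and Multicut with these objectives, since they are special cases. We have not tried to optimize the exponent $20$, but it cannot be made arbitrarily small.

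\begin{theorem}\label{thm:hard}
It is NP-hard to approximate min $\ell_\infty$ $s$--$t$ cut, and hence Min Max Correlation Clustering, within any constant factor. Moreover, there is a constant $c>0$ such that neither problem has a randomized polynomial-time $\log^c n$ approximation, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$.
\end{theorem}

Under this assumption, the approximability of Min Max Correlation Clustering is thus $\log^{\Theta(1)}n$. The previous hardness factor was $2-\eps$~\cite{KMZ}. We do not know whether a polylogarithmic ratio is possible for fixed $q\in(1,\infty)$.

The usual way to round a relaxation is to cut its metric at random. This is expensive for a vertex near the boundary of the cut, which may lose many short edges at once. Our algorithm only deletes edges that are long in some metric. Near a boundary, it passes to a new metric, obtained by conditioning on the event that two nearby points are separated, and it recurses. Few vertices lie near a boundary, so the recursion dies out after about $\log n/\log\log n$ levels. Writing down all conditionings to this depth would take quasi-polynomial time. The second half of the paper shows that polynomially many, chosen adaptively, are enough.

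\medskip
\textbf{Previous work.} For $q=1$, the best ratio on arbitrary graphs is $O(\log n)$~\cite{CGW,DEFI}, and we do not improve it. For $q=\infty$, Charikar, Gupta and Schwartz~\cite{CGS} obtained $O(\sqrt n)$. A recent paper of Rao et al.~\cite{RSDON}, which treats randomly subsampled complete graphs, lists this ratio and the $2-\eps$ hardness as the best known bounds. On complete graphs, the ratio for general $q$ went from $48$~\cite{PM} to $7$~\cite{CGS} to $5$~\cite{KMZ}, and better constants are known for $q=\infty$~\cite{HIA,CRS}.

We use several earlier ideas. Charging long edges to the relaxation and isolating the vertices near a boundary follow~\cite{CGS,KMZ}. Conditioning comes from lift-and-project hierarchies~\cite{LS,SA}, and extending a relaxation only as the rounding requires is in the spirit of~\cite{CFLP}. An entropy potential is also used to bound the length of the cut-matching game~\cite{KKOV}. Our random multipliers are a variant of the exponential shifts of Miller, Peng and Xu~\cite{MPX}. We analyze them with the perceptron mistake bound~\cite{Nov} and an enumeration of mistake patterns, as in~\cite{BPS}. The hardness proof combines the long code~\cite{BGS} with Nisan's argument relating block sensitivity to certificates~\cite{Nis}; see~\cite{AGH} for a similar decoding.

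\section{Preliminaries}

An instance consists of a vertex set $V$, disjoint edge sets $E^+$ and $E^-$, and nonnegative rational weights $w_{uv}$. We use the notation of~\cite{KMZ}. For a partition $\cP$ of $V$, let $\cut_u(\cP)$ be the weight of the positive edges at $u$ whose endpoints are separated. Let $\disagree_u(\cP)$ be $\cut_u(\cP)$ plus the weight of the negative edges at $u$ whose endpoints are together. Write $OPT=\min_\cP\|\disagree(\cP)\|_q$.

We assume that $n$ exceeds a large absolute constant, since smaller instances can be solved exactly. We also assume that $q\le\lfloor\log_2 n\rfloor$. Replacing a larger $q$ by this value changes the norm of any vector by a factor of at most $4$. Our metrics may give distance zero to distinct points.

\begin{theorem}[Padded decompositions~\cite{FRT}]\label{thm:padded}
There is an integer $D=O(\log n)$ with the following property. Given an $n$-point metric space and $\Delta>0$, one can sample in polynomial time a partition into pieces of diameter at most $\Delta$ such that, for every point $u$ and every $\rho>0$, the closed ball $\Ball(u,\rho)$ meets more than one piece with probability at most $D\rho/\Delta$.
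\end{theorem}

The following parameters are fixed throughout:
$$N=n^{22},\qquad L=\lceil\log_2N\rceil,\qquad \gamma=\frac1{100L},\qquad m=\frac{2^{16}L}{\gamma^2},\qquad M=m^2=O(L^6).$$
The depth of the recursion is an integer $k$ with $1\le k\le\lceil\ln n/\ln L\rceil$, so $L^k\le nL$. Put $\theta=1/\lceil e(4n)^{1/k}\rceil$. The distance scales at depth $j$ are defined by
\begin{equation}\label{eq:scales}
\Delta_0=\frac12,\qquad r_j=\frac{\theta\Delta_j}{2DLM},\qquad \eps_j=\frac{\gamma r_j}5,\qquad \Delta_{j+1}=\frac{\gamma^2r_j}{10}.
\end{equation}
Thus $\Delta_{j+1}=(\theta/A)\Delta_j$, where $A=20DLM/\gamma^2\le L^{11}$.

\section{Linear Relaxation}

We guess $OPT$ and scale the weights so that $OPT\le1$. The relaxation is then a feasibility problem.

Let $\cT$ be a tree with root $o$. We call its elements \emph{nodes}, to distinguish them from the vertices in $V$. Each node $\tau\ne o$ has a \emph{label} $\lambda^\tau$, which is a nonnegative vector on $V\times V$ of total mass at most $1$. For each node $\sigma$ there are variables $p_\sigma$ and $(x^\sigma_{uv})_{u,v\in V}$, and for each vertex $u$ there is a variable $z_u$. We abbreviate
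$$y^\sigma_u=\sum_{v:(u,v)\in E^+}w_{uv}x^\sigma_{uv}+\sum_{v:(u,v)\in E^-}w_{uv}(p_\sigma-x^\sigma_{uv}).$$
The polytope $K(\cT)$ is given by the following constraints, for all nodes $\sigma$, all children $\tau$ of $\sigma$, and all $u,v\in V$:
\begin{align}
&p_o=1,\qquad p_\tau=\textstyle\sum_{a,b}\lambda^\tau_{ab}\,x^\sigma_{ab},\tag{P1}\\
&x^\sigma\text{ is a metric on $V$ with values in }[0,p_\sigma],\tag{P2}\\
&\textstyle\sum_{a,b}\lambda^\tau_{ab}\,\big|x^\sigma_{ua}-x^\sigma_{ub}-x^\sigma_{va}+x^\sigma_{vb}\big|\le2x^\tau_{uv},\tag{P3}\\
&y^\sigma_u\le p_\sigma,\qquad y^\sigma_u\le t\,p_\sigma+\lceil t^{1-q}\rceil z_u\quad\text{for }t\in\{\tfrac1n,\tfrac2n,\dots,1\},\tag{P4}\\
&z_u\ge1/n,\qquad\textstyle\sum_uz_u\le2.\tag{P5}
\end{align}
With auxiliary variables for the absolute values, this is a linear program of size polynomial in $n$ and $|\cT|$. By (P1) and (P2), $p_\sigma\le1$ for every $\sigma$.

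To interpret the program, think of $x^o_{uv}$ as the probability that a random good clustering separates $u$ from $v$. For a child $\tau$ of the root, $x^\tau_{uv}$ is the probability that it also separates a pair $(a,b)$ drawn from $\lambda^\tau$.

\begin{claim}\label{cl:feasible}
If $OPT\le1$, then $K(\cT)\ne\varnothing$ for every labeled tree $\cT$.
\end{claim}
\begin{proof}
Take an optimal clustering. Let $\chi_{uv}\in\{0,1\}$ indicate that it separates $u$ and $v$, and let $y_u\le1$ be its disagreements at $u$. Going down the tree, define $p_\sigma$ by (P1) and set $x^\sigma=p_\sigma\chi$. Put $z_u=y_u^q+1/n$. Then (P2) and (P5) hold.

The quantity $|\chi_{ua}-\chi_{ub}-\chi_{va}+\chi_{vb}|$ is at most $2$, and it vanishes if $\chi_{ab}=0$ or $\chi_{uv}=0$. So it is at most $2\chi_{ab}\chi_{uv}$, which gives (P3). Finally, $y_u^\sigma=p_\sigma y_u$ and $y_u\le t+t^{1-q}y_u^q$, which gives (P4).
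\end{proof}

\begin{claim}\label{cl:cost}
Every point of $K(\cT)$ satisfies $y^\sigma_u\le4z_u^{1/q}P^{1-1/q}$ for all $P>0$ with $P\ge p_\sigma$.
\end{claim}
\begin{proof}
If $p_\sigma=0$, then $y_u^\sigma=0$. Otherwise, let $s=(z_u/p_\sigma)^{1/q}\ge1/n$. It suffices to show that $y^\sigma_u\le4sp_\sigma$. For $s\ge1$ this follows from $y^\sigma_u\le p_\sigma$. For $s<1$, apply (P4) with some $t\in[s,2s]$ to get $y^\sigma_u\le2sp_\sigma+2s^{1-q}z_u=4sp_\sigma$.
\end{proof}

\section{Correlation Clustering on Arbitrary Graphs}

This section derives Theorem~\ref{thm:main} from the following bound.

\begin{theorem}\label{thm:k}
For every $1\le k\le\lceil\ln n/\ln L\rceil$, minimum $\ell_q$ disagreements has a randomized polynomial-time $O(L^{19}n^{1/k}A^{k/q})$ approximation algorithm. The degree of the running time does not depend on $k$ or $q$.
\end{theorem}

The rounding needs a tree in which any long walk with small steps at a node is detected by one of its children. Only a few children may be responsible for each vertex.

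\begin{definition}
A \emph{separating system} consists of a labeled tree $\cT$ of depth at most $k$, a point of $K(\cT)$, and sets $U_\sigma\subseteq V$ with $U_o=V$. In addition, for each node $\sigma$ of depth $j<k$ and each $u\in U_\sigma$, it specifies a set $\ch_\sigma(u)$ of at most $M$ children of $\sigma$, so that the following hold.
\begin{itemize}
\item[(S1)] If $\tau\in\ch_\sigma(u)$, then $u\in U_\tau$ and $p_\tau\le5Lr_j$.
\item[(S2)] Let $u_0,\dots,u_l\in U_\sigma$. Suppose that consecutive points are at $x^\sigma$-distance at most $\eps_j$ and that $x^\sigma_{u_0u_l}>Lr_j$. Then there are indices $s_0<s_1$ and a child $\tau\in\bigcap_{s_0\le s\le s_1}\ch_\sigma(u_s)$ such that the $x^\tau$-distance between $u_{s_0}$ and $u_{s_1}$ exceeds $\Delta_{j+1}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:system}
There is a randomized polynomial-time algorithm that finds a separating system with probability at least $1/2$ whenever $OPT\le1$.
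\end{theorem}

We prove Theorem~\ref{thm:system} in Section~\ref{sec:system}. Here we show how to use it.

\subsection{Algorithm for Rounding a Separating System}

\begin{theorem}\label{thm:round}
Given a separating system, one can sample in polynomial time a partition $\cP$ of $V$ such that, with probability at least $1/2$, every cluster has $x^o$-diameter at most $1/2$ and
$$\|\cut(\cP)\|_q=O(L^{19}n^{1/k}A^{k/q}).$$
\end{theorem}

The algorithm calls $\textsc{Round}(o,V)$, which deletes some positive edges. It then outputs the connected components of the positive edges that survive.

\medskip
\noindent\textbf{Procedure} $\textsc{Round}(\sigma,W)$, where $\sigma$ has depth $j$ and $W\subseteq U_\sigma$.
\begin{enumerate}
\item If $j=k$, return.
\item Delete every positive edge $(u,v)$ with $u,v\in W$ and $x^\sigma_{uv}>\eps_j$.
\item Independently sample a padded decomposition of $(V,x^\sigma)$ with parameter $\Delta_j$. \emph{Mark} each $u\in W$ for which $\Ball(u,2Lr_j)$ meets more than one piece.
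\item For each child $\tau$ of $\sigma$, let $W_\tau$ be the set of vertices $u$ marked in this call with $\tau\in\ch_\sigma(u)$. If $W_\tau\neq\varnothing$, call $\textsc{Round}(\tau,W_\tau)$.
\end{enumerate}
By (S1), $W_\tau\subseteq U_\tau$. Each node is called at most once.

\subsection{Analysis}

Say that a call \emph{contains} $u$ if $u\in W$. Given the past, such a call marks $u$ with probability at most $2DLr_j/\Delta_j=\theta/M$. If it does, it passes $u$ to at most $M$ children. Hence the expected number of calls of depth $j$ that contain $u$ is at most $\theta^j$.

Let $\cE$ be the event that every vertex is marked fewer than $k$ times. On $\cE$, there is no call of depth $k$, and each vertex is contained in at most $1+(k-1)M\le kM$ calls.

\begin{lemma}\label{lem:E}
$\Pr(\cE)\ge3/4$.
\end{lemma}
\begin{proof}
List the calls containing $u$ in the order in which they start. If $u$ is marked $k$ times, then its first $k$ marks occur among the first $kM$ of these calls. This has probability at most $\binom{kM}k(\theta/M)^k\le(e\theta)^k\le1/(4n)$. Take a union bound over $u$.
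\end{proof}

\begin{lemma}\label{lem:diam}
Suppose that $\cE$ holds, and consider a call $\textsc{Round}(\sigma,W)$ of depth $j$. The ends of any path of surviving edges inside $W$ are at $x^\sigma$-distance at most $\Delta_j$.
\end{lemma}
\begin{proof}
We use induction from the leaves of the recursion. Suppose that the ends of such a path are more than $\Delta_j$ apart. They lie in different pieces of the padded decomposition, so some edge $(v,v')$ of the path joins two different pieces. One end of the path is at distance more than $\Delta_j/2\ge Lr_j$ from $v$. Follow the path from $v$ towards that end, and stop at the first vertex at distance more than $Lr_j$ from $v$.

All edges of the path have length at most $\eps_j$. So each vertex of this subpath is within $Lr_j+2\eps_j\le2Lr_j$ of both $v$ and $v'$, and is therefore marked. By (S2), a part of the subpath lies in some $W_\tau$ and has ends at $x^\tau$-distance more than $\Delta_{j+1}$. Then $\textsc{Round}(\tau,W_\tau)$ was called, and this contradicts the induction hypothesis.
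\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
On $\cE$, the diameter bound is Lemma~\ref{lem:diam} at the root. For the cost, let $P_j=50L\Delta_j/\gamma^2$. We have $P_0\ge1$ and $P_{j+1}=5Lr_j$, so by (S1) every called node $\sigma$ of depth $j$ has $p_\sigma\le P_j$. By~\eqref{eq:scales},
$$P_j\ge(\theta/A)^j,\qquad R:=\frac{P_j}{\eps_j}=\frac{500DL^2M}{\gamma^3\theta}=O(L^{12}n^{1/k}).$$
A call deletes edges at $u$ only if it contains $u$. By Claim~\ref{cl:cost}, their total weight is at most
$$y^\sigma_u/\eps_j\le4R\,(z_u/P_j)^{1/q}.$$
Let $Z$ be the sum of $z_u/P_j$ over all vertices $u$, all $j<k$, and all calls of depth $j$ that contain $u$. Every positive edge cut by $\cP$ was deleted. So on $\cE$, H\"older's inequality gives
$$\|\cut(\cP)\|_q^q\le(4R)^q(kM)^{q-1}Z.$$
Moreover, $\mathbb E Z\le\sum_uz_u\sum_{j<k}\theta^j/P_j\le2A^k$. By Markov's inequality and Lemma~\ref{lem:E}, with probability at least $1/2$ both $\cE$ and $Z\le8A^k$ hold. In that case $\|\cut(\cP)\|_q\le32RkMA^{k/q}=O(L^{19}n^{1/k}A^{k/q})$.
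\end{proof}

\subsection{Proofs of Theorems~\ref{thm:k} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
We may assume that the weights are positive integers. If $OPT=0$, the components of $E^+$ are optimal. Otherwise $OPT$ lies between $1$ and twice the total weight. Trying powers of two, we get polynomially many guesses, one of which satisfies $OPT\le B\le2\,OPT$. For each guess $B$, divide the weights by $B$ and run the algorithms of Theorems~\ref{thm:system} and~\ref{thm:round}.

For the right guess, both succeed with probability at least $1/4$. A negative edge inside a cluster then has $1-x^o_{uv}\ge1/2$. By Claim~\ref{cl:cost}, the weight of such edges at $u$ is at most $2y^o_u\le8z_u^{1/q}$. Hence, in the scaled instance, $\|\disagree(\cP)\|_q\le\|\cut(\cP)\|_q+16$ and $OPT\ge1/2$. We repeat the whole procedure $n$ times and return the best clustering found.
\end{proof}

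\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k^*=\ln n/\ln L$. If $q<k^*$, take $k=\lceil\sqrt{qk^*}\,\rceil$. Then both $n^{1/k}$ and $A^{k/q}$ are $\exp(O(\sqrt{\ln n\ln L/q}))$.

If $q\ge k^*$, take $k=\lceil k^*\rceil$. Then $n^{1/k}\le L$ and $A^{k/q}\le(nL)^{11/q}=\exp(O(\ln n/q))$. In this range, $\ln n/q\le\sqrt{\ln n\ln L/q}$. For $q=\lfloor\log_2n\rfloor$ we have $A^{k/q}=O(1)$, so the ratio is $O(L^{20})$.
\end{proof}

\section{Constructing a Separating System}\label{sec:system}

We now prove Theorem~\ref{thm:system}. The children that a node needs depend on its metric, but adding them adds constraints and may change that metric. We therefore alternate between extending the tree and solving the program, and use a potential function to bound the total number of changes.

\subsection{The Algorithm}

\textbf{Trackers.} Put $\delta=\gamma^2/300$ and $J=3L/\delta$. We write $x$ for a point of the current polytope $K=K(\cT)$.

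A \emph{tracker} $T$ maintains an affine approximation to a convex function. It has a weight $\omega_T>0$ and a compact convex set $H_T$ of affine functions of $x$. We require that $0\in H_T$ and that $\phi_T(x):=\max_{h\in H_T}h(x)$ is at most $L$ on $K$. The \emph{gap} of $h\in H_T$ at $x$ is $\phi_T(x)-h(x)\ge0$.

The tracker stores a function $f_T\in H_T$ and a counter. To \emph{take a snapshot} is to record a copy of $f_T$ and set the counter to zero. A new tracker sets $f_T=0$ and takes a snapshot. All trackers are updated together, as follows.

\medskip
\noindent\textbf{Procedure} \textsc{Update}.
\begin{enumerate}
\item Find a saddle point $(x,(g_T))$ of $\sum_T\omega_Tg_T(x)$. Here $x\in K$ minimizes, and each $g_T$ maximizes over the convex hull of $\{f_T\}\cup\{h-\delta:h\in H_T\}$.
\item Write $g_T=(1-\alpha_T)f_T+\alpha_T(h_T-\delta)$, with $\alpha_T\in[0,1]$ and $h_T\in H_T$. Replace $f_T$ by $(1-\alpha_T)f_T+\alpha_Th_T$, and add $\alpha_T$ to the counter.
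\item Take a snapshot of every tracker whose counter is at least $1/2$. Return $x$.
\end{enumerate}
The saddle point exists by Claim~\ref{cl:feasible} and the minimax theorem.

A node $\sigma$ of depth $j<k$ has two kinds of trackers. In describing them, write $r=r_j$. Functions in $H_T$ are stored through their parameters.

A \emph{vertex tracker} belongs to a vertex $u\in U_\sigma$. Its functions are
$$\eta-\frac2r\sum_a\nu(a)x^\sigma_{ua},$$
where $\nu$ is a probability distribution on $V$ and $\eta$ lies between $0$ and the entropy $-\sum_a\nu(a)\ln\nu(a)$. The point mass at $u$ gives the zero function, as $x^\sigma_{uu}=0$. By the Gibbs variational formula, $\phi_T=\ln\sum_ae^{-2x^\sigma_{ua}/r}\le\ln n$.

A \emph{pair tracker} is specified by a probability distribution $\kappa$ on $V\times V$. Its functions are
$$\sum_{a,b}\lambda_{ab}\Big(1-\frac{x^\sigma_{ab}}{4Lr}\Big),\qquad0\le\lambda_{ab}\le\kappa_{ab}.$$
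Here $\phi_T=\sum_{a,b}\kappa_{ab}(1-x^\sigma_{ab}/(4Lr))^+\le1$. A small gap means that $\lambda$ is essentially the part of $\kappa$ carried by nearby pairs.

Each tracker has a \emph{size} and a \emph{level}. Vertex trackers at depth $j$ have size $1$ and level $2j$. Pair trackers at depth $j$ have level $2j+1$, and their sizes are set below. The weight of a tracker is $\text{size}\cdot\Lambda^{-\text{level}}$, where $\Lambda=8MJ\le L^{10}$.

\medskip
\noindent\textbf{Centers and walls.} Each node of depth less than $k$ keeps its own sequence of \emph{centers} $c_1,c_2,\dots$, which are nonnegative unit vectors in Euclidean space $\mathbb R^V$. After $c_i$ is appended, we draw an independent integer $G_i\ge0$ with $\Pr(G_i\ge g)=2^{-g}$ and set $\pi_i=(1+\gamma)^{G_i}$. The \emph{score} of center $i$ at a unit vector $\psi$ is
$$S_i(\psi)=\pi_i\ip\psi{c_i}.$$
For each ordered pair $i\ne i'$, the node keeps a set $W_{ii'}\subseteq V$, initially empty, called a \emph{wall}. It collects the vertices for which both scores have been close to the highest one.

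\medskip
\noindent\textbf{Procedure} \textsc{Extend}. Visit the nodes of depth less than $k$ from the root down, including newly created ones. At a node $\sigma$:
\begin{enumerate}
\item Create a vertex tracker for each $u\in U_\sigma$ that has none. For each new snapshot $(\nu,\eta)$ of a vertex tracker of $\sigma$, append the center $(\sqrt{\nu(a)})_{a\in V}$. Let $\hat c_u$ be the center given by the latest snapshot for $u$.
\item For each $u\in U_\sigma$, compute the list
$$\cL_\sigma(u)=\{i:S_i(\hat c_u)\ge\max\nolimits_{i'}S_{i'}(\hat c_u)-4\gamma\}.$$
Add $u$ to $W_{ii'}$ for all distinct $i,i'\in\cL_\sigma(u)$.
\item If a nonempty wall $W_{ii'}$ has no tracker of size at least $|W_{ii'}|$, give it a new pair tracker with $\kappa_{ab}=c_i(a)^2c_{i'}(b)^2$. Its size is the least power of two that is at least $|W_{ii'}|$.
\item For each nonempty wall $W_{ii'}$, consider the latest snapshot $\lambda$ of its newest tracker. If no child has been created for this snapshot, create a child of $\sigma$ with label $\lambda$. The child $\tau$ of this snapshot is the wall's \emph{current child}. Set $U_\tau=W_{ii'}$.
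\end{enumerate}
Nodes, trackers, centers and members of walls are never removed.

\medskip
\noindent\textbf{Main loop.} Start with the root alone and $U_o=V$. Run \textsc{Extend} and then \textsc{Update}, and repeat until \textsc{Update} takes no snapshot. Output the tree and the last point $x$. Let $\ch_\sigma(u)$ consist of the current children of the walls $W_{ii'}$ with distinct $i,i'\in\cL_\sigma(u)$. The algorithm aborts if $K$ is empty or if the total number of snapshots reaches $N$.

\subsection{Analysis}

Assume that $OPT\le1$. We first bound the number of snapshots per tracker and the lengths of the lists. Together, these bounds show that the algorithm is unlikely to abort. We then verify (S1) and (S2).

\begin{lemma}\label{lem:track}
(a) After each \textsc{Update}, the latest snapshot of every tracker has gap at most $3\delta$ at the returned point.

(b) Let $n_T$ be the number of snapshots that $T$ has taken. At all times, $\sum_T\omega_Tn_T\le J\sum_T\omega_T$.
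\end{lemma}
\begin{proof}
(a) At the saddle point, $g_T(x)\ge\phi_T(x)-\delta$. The new $f_T$ equals $g_T+\alpha_T\delta$, so its gap is at most $\delta$. Let $\hat f$ be the latest snapshot. The values $\alpha_T$ used since that snapshot sum to less than $1/2$, so the product $\mu$ of the corresponding factors $1-\alpha_T$ exceeds $1/2$. We have $f_T=\mu\hat f+(1-\mu)h$ for some $h\in H_T$. Since the gap of $h$ is nonnegative, the gap of $\hat f$ is at most $2\delta$.

(b) Let $\Phi=\min_{x\in K}\sum_T\omega_Tf_T(x)$. Initially $\Phi=0$, and always $\Phi\le L\sum_T\omega_T$. A new tracker does not change $\Phi$. A new node cannot decrease it, because all old constraints remain.

In \textsc{Update}, the maximizer may choose $g_T=f_T$, so the value of the saddle point is at least $\Phi$. Thus the chosen functions satisfy $\sum_T\omega_Tg_T\ge\Phi$ on all of $K$. Since the new $f_T$ is $g_T+\alpha_T\delta$, the potential $\Phi$ grows by at least $\delta\sum_T\omega_T\alpha_T$. Each snapshot after a tracker's first requires its counter to grow by at least $1/2$. Therefore $\sum_T\omega_Tn_T\le(1+2L/\delta)\sum_T\omega_T$.
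\end{proof}

The vectors $\hat c_u$ depend on the earlier multipliers $\pi_i$. For this reason we bound the lists for all unit vectors at once. Call center $i$ of a node a \emph{near-record} for $\psi$ if
$$S_i(\psi)\ge\max\{1,S_1(\psi),\dots,S_{i-1}(\psi)\}-4\gamma.$$
The center $\hat c_u$ has score at least $1$ at $\hat c_u$. Hence every member of $\cL_\sigma(u)$ is a near-record for $\hat c_u$.

\begin{lemma}\label{lem:records}
With probability at least $1-2/N$, the following holds throughout the run. All multipliers lie in $[1,1.03]$, and at each node every unit vector has at most $m$ near-records.
\end{lemma}
\begin{proof}
There are at most $N$ centers. So with probability at least $1-N2^{-2L}\ge1-1/N$, all $G_i$ are less than $2L$, and then $\pi_i\le e^{0.02}<1.03$.

Fix a node by its position in the order of creation. A \emph{pattern} is a set $I\subseteq\{1,\dots,N\}$ of at most $\gamma^{-2}$ indices, with a sign $b_i$ for each $i\in I$. There are at most $(2N+1)^{1/\gamma^2}\le e^{2L/\gamma^2}$ patterns. For a fixed pattern, define
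$$v_i=\gamma\sum_{i'\in I,\,i'<i}b_{i'}c_{i'},\qquad \tilde S_i=\pi_i\ip{v_i}{c_i},\qquad B_i=\max\big(\{1\}\cup\{\tilde S_{i'}:i'<i,\ i'\notin I\}\big).$$
An index $i\notin I$ is a \emph{hit} if $\tilde S_i\ge B_i-7\gamma$, and a \emph{jump} if $\tilde S_i\ge B_i+\gamma$.

Both $\ip{v_i}{c_i}$ and $B_i$ are determined before $G_i$ is drawn. Given the past, a hit is therefore either impossible or an event of the form $G_i\ge g$ for an integer $g\ge0$. In the latter case $G_i\ge g+9$ gives a jump, since $(1+9\gamma)(B_i-7\gamma)\ge B_i+\gamma$. So each hit is a jump with conditional probability at least $2^{-9}$. By the Chernoff bound, the probability that there are $m/2$ hits, with at most $1/\gamma$ jumps among the first $m/2$ of them, is at most $\exp(-m/2^{13})=e^{-8L/\gamma^2}$. By a union bound, with probability at least $1-1/N$ this happens for no pattern and no node.

Assume both good events, and let $\psi$ be any unit vector. We build a pattern by scanning the centers in order. Put $i$ in $I$ if $|\ip{\psi-v_i}{c_i}|>\gamma$, and let $b_i$ be the sign of this inner product. Each such step gives $\|\psi-v_{i+1}\|^2\le\|\psi-v_i\|^2-\gamma^2$, so $|I|\le\gamma^{-2}$.

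For $i\notin I$ we have $|\tilde S_i-S_i(\psi)|\le1.03\gamma$. Hence every near-record for $\psi$ outside $I$ is a hit. Also, $\tilde S_i<2$ for $i\notin I$, so there are at most $1/\gamma$ jumps and therefore fewer than $m/2$ hits. The number of near-records is at most $\gamma^{-2}+m/2\le m$.
\end{proof}

From now on, assume the conclusion of Lemma~\ref{lem:records}. In particular, $|\ch_\sigma(u)|\le m^2=M$.

\begin{lemma}\label{lem:size}
The algorithm does not abort.
\end{lemma}
\begin{proof}
The polytope is nonempty by Claim~\ref{cl:feasible}. Consider any moment of the run. Let $X_l$ be the total size of the trackers of level $l$. Let $Y_l$ be the same sum, with each tracker counted once for every snapshot it has taken. We claim that $X_{l+1}\le4MY_l$.

Suppose that $l$ is even. When $u$ enters a wall $W_{ii'}$, both $i$ and $i'$ are near-records for $\hat c_u$. So one snapshot of a vertex tracker accounts for at most $M$ insertions into walls during the whole run. The sizes of the trackers of a wall $W$ are distinct powers of two smaller than $2|W|$, and they sum to at most $4|W|$. This proves the claim for even $l$.

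Suppose that $l$ is odd. A snapshot of a pair tracker creates at most one child $\tau$, and $|U_\tau|$ never exceeds the size of that tracker. Thus $X_{l+1}\le Y_l$.

Let $\Omega=\sum_l\Lambda^{-l}X_l$ be the total weight of all trackers. Since $X_0\le n$, Lemma~\ref{lem:track}(b) gives
$$\Omega\le n+\frac{4M}\Lambda\sum_l\Lambda^{-l}Y_l\le n+\frac{4MJ}\Lambda\,\Omega=n+\frac\Omega2.$$
Hence $\Omega\le2n$. Every weight is at least $\Lambda^{-2k}$, so the number of snapshots is at most
$$2nJ\Lambda^{2k}\le2nJ(nL)^{20}<N.$$
\end{proof}

The last \textsc{Update} takes no snapshot. So all snapshots used in the last \textsc{Extend} to define the vectors $\hat c_u$ and the current children have gap at most $3\delta$ at the output point. Fix a node $\sigma$ of depth $j<k$, and write $r=r_j$ and $d(u,v)=x^\sigma_{uv}$. Call a pair $(a,b)$ \emph{close} if $d(a,b)\le2Lr$.

\begin{claim}\label{cl:pair}
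Let $\tau$ be the current child of a wall of $\sigma$, with label $\lambda$, and let $\kappa$ be the wall's distribution. Then $p_\tau\le5Lr$ and $\sum_{(a,b)\text{ close}}(\kappa_{ab}-\lambda_{ab})\le\gamma^2/50$.
\end{claim}
\begin{proof}
The gap of $\lambda$ is
$$\sum_{a,b}(\kappa_{ab}-\lambda_{ab})\Big(1-\frac{d(a,b)}{4Lr}\Big)^++\sum_{a,b}\lambda_{ab}\Big(\frac{d(a,b)}{4Lr}-1\Big)^+\le3\delta.$$
The second sum shows that $p_\tau=\sum_{a,b}\lambda_{ab}d(a,b)\le4Lr(1+3\delta)\le5Lr$. In the first sum, close pairs have coefficient at least $1/2$, so their missing mass is at most $6\delta=\gamma^2/50$.
\end{proof}

Together with step 4 of \textsc{Extend}, this proves (S1). For (S2), associate with each $u\in U_\sigma$ the unit vector
$$\psi_u(a)=\frac{e^{-d(u,a)/r}}{\big(\sum_be^{-2d(u,b)/r}\big)^{1/2}}.$$
The denominator is at least $1$, so $\psi_u(a)\le e^{-d(u,a)/r}$. The \emph{lag} of center $i$ at $u$ is $\max_{i'}S_{i'}(\psi_u)-S_i(\psi_u)$.

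\begin{claim}\label{cl:lag}
Let $u,v\in U_\sigma$.
\begin{itemize}
\item[(a)] If $i$ has lag at most $3\gamma$ at $u$, then $i\in\cL_\sigma(u)$ and $\ip{\psi_u}{c_i}\ge0.9$.
\item[(b)] If some center has lag at most $3\gamma$ at both $u$ and $v$, then $d(u,v)\le Lr$.
\item[(c)] If $d(u,v)\le\eps_j$, then $|S_i(\psi_u)-S_i(\psi_v)|\le\gamma/2$ for every $i$.
\end{itemize}
\end{claim}
\begin{proof}
(a) Let $(\nu,\eta)$ be the latest snapshot for $u$. Since $\eta$ is at most the entropy of $\nu$, its gap is at least
$$\sum_a\nu(a)\ln\frac{\nu(a)}{\psi_u(a)^2}\ge-2\ln\ip{\hat c_u}{\psi_u}\ge2-2\ip{\hat c_u}{\psi_u}=\|\hat c_u-\psi_u\|^2,$$
where the first step is Jensen's inequality. Thus $\|\hat c_u-\psi_u\|\le\sqrt{3\delta}=\gamma/10$. Replacing $\psi_u$ by $\hat c_u$ changes each score by at most $0.11\gamma$, so $i\in\cL_\sigma(u)$. The highest score at $\psi_u$ is at least $\ip{\psi_u}{\hat c_u}\ge1-\gamma$. Hence $\ip{\psi_u}{c_i}\ge(1-4\gamma)/1.03\ge0.9$.

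(b) By (a), both $\psi_u$ and $\psi_v$ are within $\sqrt{0.2}$ of that center, so $\ip{\psi_u}{\psi_v}\ge0.6$. By the triangle inequality for $d$, we also have $\ip{\psi_u}{\psi_v}\le ne^{-d(u,v)/r}$. Thus $d(u,v)\le r\ln(2n)\le Lr$.

(c) Corresponding coordinates of $\psi_u$ and $\psi_v$ differ by a factor of at most $e^{2\eps_j/r}=e^{0.4\gamma}$. Scores lie in $[0,1.03]$, and $1.03(e^{0.4\gamma}-1)\le\gamma/2$.
\end{proof}

\begin{lemma}\label{lem:S2}
The output satisfies (S2).
\end{lemma}
\begin{proof}
Let $u_0,\dots,u_l$ be as in (S2). We find a wall that the sequence crosses, and then show that the crossing is long in the metric of the wall's child.

\smallskip
\noindent\textbf{Finding the wall.} Let $i$ have lag zero at $u_0$. By Claim~\ref{cl:lag}(b), its lag at $u_l$ exceeds $3\gamma$. Let $s_1$ be the first index at which its lag exceeds $\gamma$, and let $i'$ have lag zero at $u_{s_1}$. Let $s_0<s_1$ be the last index before $s_1$ at which the score of $i$ is at least that of $i'$. The index $0$ qualifies, so $s_0$ exists.

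By Claim~\ref{cl:lag}(c), lags and differences of scores change by at most $\gamma$ per step. So for $s_0\le s\le s_1$, the lag of $i$ at $u_s$ is at most $2\gamma$, and the score of $i'$ is at least that of $i$ minus $\gamma$. Both lags are then at most $3\gamma$, and $i,i'\in\cL_\sigma(u_s)$. Therefore the current child $\tau$ of $W_{ii'}$ belongs to $\ch_\sigma(u_s)$ for all these $s$.

\smallskip
\noindent\textbf{Length of the crossing.} Put $u=u_{s_0}$ and $v=u_{s_1}$. By Claim~\ref{cl:lag}(b), $d(u,v)\le Lr$. By the choice of $s_0$ and $s_1$,
$$S_i(\psi_u)S_{i'}(\psi_v)-S_{i'}(\psi_u)S_i(\psi_v)\ge S_i(\psi_u)\big(S_{i'}(\psi_v)-S_i(\psi_v)\big)\ge0.9\gamma.$$
Dividing by $\pi_i\pi_{i'}\le1.03^2$ and expanding, we obtain
\begin{equation}\label{eq:det}
\sum_{a,b}c_i(a)c_{i'}(b)\big[\psi_u(a)\psi_v(b)-\psi_u(b)\psi_v(a)\big]\ge0.8\gamma.
\end{equation}
Let $Q_{ab}=d(u,a)-d(u,b)-d(v,a)+d(v,b)$ and $\xi_{ab}=\min\{1,|Q_{ab}|/r\}$. The bracket in~\eqref{eq:det} equals $\psi_u(a)\psi_v(b)(1-e^{Q_{ab}/r})$, which is at most $\psi_u(a)\psi_v(b)\xi_{ab}$.

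If $(a,b)$ is not close, then $d(u,a)+d(v,b)>Lr$, and so $\psi_u(a)\psi_v(b)\le e^{-L}$. Such pairs contribute at most $n^2e^{-L}\le0.3\gamma$ to~\eqref{eq:det}. Close pairs therefore contribute at least $\gamma/2$. Since $\kappa_{ab}=c_i(a)^2c_{i'}(b)^2$ and $\sum_{a,b}\psi_u(a)^2\psi_v(b)^2=1$, the Cauchy--Schwarz inequality gives
$$\sum_{(a,b)\text{ close}}\kappa_{ab}\,\xi_{ab}^2\ge\frac{\gamma^2}4.$$
Let $\lambda$ be the label of $\tau$. By (P3) and Claim~\ref{cl:pair},
$$\frac{2x^\tau_{uv}}r\ge\sum_{a,b}\lambda_{ab}\frac{|Q_{ab}|}r\ge\sum_{(a,b)\text{ close}}\lambda_{ab}\,\xi_{ab}^2\ge\frac{\gamma^2}4-\frac{\gamma^2}{50}>\frac{\gamma^2}5.$$
Hence $x^\tau_{uv}>\gamma^2r/10=\Delta_{j+1}$.
\end{proof}

\noindent\textbf{Running time and precision.} Every tracker, center and non-root node is associated with a snapshot, and so is every iteration but the last. There are thus at most $N$ of each, and at most $N^2$ walls.

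To work with rational numbers, let $\zeta=N^{-2}$. In the definition of entropy, replace $-t\ln t$ by a concave piecewise linear lower bound that vanishes at $0$ and $1$ and has error at most $\zeta/n$. Polynomially many pieces suffice, and $\phi_T$ drops by at most $\zeta$. Each $H_T$ then has a linear description of polynomial size. So the saddle point is found by linear programming, and $x$ is exactly feasible.

After each update, round the parameters of $f_T$ to a fixed polynomial number of bits, staying in $H_T$ and changing $f_T$ by at most $\zeta$ on $K$. Over the whole run, this changes the gaps by $O(N\zeta)$ and the potential $\Phi$ by at most $N\zeta\sum_T\omega_T$. Lemma~\ref{lem:track} remains valid, since we proved it with $2\delta$ in place of $3\delta$ and $1+2L/\delta$ in place of $J$.

Finally, the lists need not be computed exactly. Our proofs use only that $\cL_\sigma(u)$ contains all centers within $3.5\gamma$ of the highest score at $\hat c_u$, and none that is more than $4\gamma$ below it. This completes the proof of Theorem~\ref{thm:system}.

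\appendix
\section{Hardness of Approximation}

A Label Cover instance is a bipartite graph with an alphabet $\Sigma_a$ for each vertex $a$. Each edge $(a,b)$, with $a$ on the left, carries a map $\pi_{ab}:\Sigma_a\to\Sigma_b$. A labeling satisfies the edge if $\pi_{ab}$ sends the label of $a$ to the label of $b$. We use the following consequence of the PCP theorem and parallel repetition.

\begin{theorem}[\cite{ALMSS,Raz}]\label{thm:lc}
Given an integer $g\ge2$ and a 3CNF formula of size $h$, one can construct in time $h^{O(\log g)}$ a Label Cover instance with alphabets of size at most $R=g^{O(1)}$ and the following properties. If the formula is satisfiable, some labeling satisfies all edges. Otherwise, every labeling satisfies less than a $g^{-3}$ fraction of the edges.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
From the instance of Theorem~\ref{thm:lc}, we build a graph whose min $\ell_\infty$ $s$--$t$ cut has value at most $1$ if the formula is satisfiable, and at least $g$ otherwise.

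\smallskip
\noindent\textbf{Reduction.} Create terminals $s$ and $t$, and a vertex $(a,X)$ for each Label Cover vertex $a$ and each $X\subseteq\Sigma_a$. To \emph{tie} two vertices means to join them by an edge of weight $g$. Tie every $(a,\varnothing)$ to $s$ and every $(a,\Sigma_a)$ to $t$. For each Label Cover edge $(a,b)$ and each $Y\subseteq\Sigma_b$, tie $(b,Y)$ to $(a,\pi_{ab}^{-1}(Y))$.

For each $(a,X)$ and each $g$-tuple of pairwise disjoint sets $B_1,\dots,B_g\subseteq\Sigma_a$, add a star on $g+1$ new vertices with unit weight edges. Tie its center to $(a,X)$ and its $i$-th leaf to $(a,X\triangle B_i)$.

\smallskip
\noindent\textbf{Completeness.} Take a labeling that satisfies all edges. Put $(a,X)$ on the side of $t$ exactly when $X$ contains the label of $a$, and put each star vertex with the vertex to which it is tied. No tie is cut. In each star, at most one $B_i$ contains the label, so at most one edge is cut. The stars are vertex disjoint, so the value is at most $1$.

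\smallskip
\noindent\textbf{Soundness.} Take a cut of value less than $g$. It cuts no tie. Call $X\subseteq\Sigma_a$ \emph{accepted} if $(a,X)$ is on the side of $t$. Then $\Sigma_a$ is accepted and $\varnothing$ is not. No star loses all its edges, so there is no $X$ with $g$ disjoint sets $B_i$ such that every $X\triangle B_i$ has the opposite status to $X$.

Removing any one element from a minimal accepted set changes its status. Hence every minimal accepted set has fewer than $g$ elements. Taking $X=\varnothing$ shows that a family of disjoint accepted sets has fewer than $g$ members. For a left vertex $a$, let $C_a$ be the union of a maximal family of disjoint minimal accepted sets. Then $|C_a|<g^2$, and $C_a$ meets every accepted subset of $\Sigma_a$. For a right vertex $b$, let $Y_b$ be a minimal accepted set.

For each edge $(a,b)$, the set $\pi_{ab}^{-1}(Y_b)$ is accepted, so it meets $C_a$. Independent uniform labels from the sets $C_a$ and $Y_b$ therefore satisfy each edge with probability at least $g^{-3}$. By Theorem~\ref{thm:lc}, the formula is satisfiable.

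\smallskip
\noindent\textbf{Parameters.} The graph has $n\le h^{O(\log g)}(2g+2)^{R+1}$ vertices. For constant $g$ this is polynomial, which gives the first statement. For the second, take $g=\lfloor(\log h)^{c_1}\rfloor$, with $c_1>0$ small enough that $R\le\log h$. Then $n\le h^{O(\log\log h)}$, and $g>(\log n)^{c_1/3}$ for large $h$. So $c=c_1/3$ works.

For Correlation Clustering, make all edges positive and add a negative edge $(s,t)$ of weight $g$. A clustering of value less than $g$ separates $s$ from $t$, and the cluster of $t$ defines a cut of value less than $g$. The same gap follows.
\end{proof}

\end{document}
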